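\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\bG}{\mathbf G}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\U}{\mathcal U}
\newcommand{\Fol}{\textup{F\o l}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Comm}{\operatorname{Comm}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\setminus}{\smallsetminus}

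\begin{document}

\title{Uniform exponential growth and uniform non-amenability for systolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finitely generated subgroup of a systolic group is either virtually abelian or uniformly non-amenable, with a constant that depends only on the ambient group. In particular, systolic groups, and hence finitely presented $C(6)$ small cancellation groups, have uniform exponential growth unless they are virtually abelian.

We deduce this from a criterion for groups acting with bounded stabilisers on graphs of bounded valence. If local minima of weighted sums of distances are global, then the elements that almost preserve a given probability measure generate a virtually abelian group. The criterion also applies to graphs with convex balls, to bucolic graphs, and to products of these.
\end{abstract}

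\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
The \emph{growth rate} and the \emph{F\o lner constant} of a finite subset $S$ of a group are
\[
\omega(S)=\lim_{k\to\infty}\bigl|(S\cup S^{-1}\cup\{1\})^k\bigr|^{1/k},
\qquad
\Fol(S)=\inf_F\frac{|SF\setminus F|}{|F|},
\]
where $F$ ranges over the non-empty finite subsets of $\langle S\rangle$. Taking $F$ to be a ball shows that $\omega(S)\ge1+\Fol(S)$. A finitely generated group has \emph{uniform exponential growth} if $\inf_S\omega(S)>1$, and is \emph{uniformly non-amenable} \cite{ABLRSV} if $\inf_S\Fol(S)>0$, the infima being taken over its finite generating sets.

Gromov asked whether exponential growth is always uniform. Wilson found the first counterexamples \cite{Wilson}, and Sauer and Schesler recently showed that Thompson's group $V$ is a finitely presented one. They ask whether there is a counterexample of finite virtual cohomological dimension \cite{SS}. On the other hand, Gromov's question has a positive answer for linear groups \cite{EMO,BG} and under several forms of non-positive curvature. These include hyperbolic and relatively hyperbolic groups \cite{Koubi,Xie}, many hierarchically hyperbolic groups \cite{ANS}, and groups acting freely on $\mathrm{CAT}(0)$ square complexes \cite{KS,GJN}. Legaspi and Steenbock obtained a universal lower bound for the growth rates of $C''(\lambda)$ small cancellation groups with $\lambda$ sufficiently small \cite{LS}.

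A simplicial complex is \emph{systolic} if it is flag, connected and simply connected, and its vertex links have no induced cycles of length $4$ or $5$. A group is \emph{systolic} if it acts properly and cocompactly on such a complex \cite{JS}. These groups can have arbitrarily large cohomological dimension, and they include all finitely presented $C(6)$ groups as well as the uniform lattices of all $\widetilde A_2$ buildings. None of the above results covers this class.

\begin{question}\label{q:main}
Does every systolic group that is not virtually abelian have uniform exponential growth?
\end{question}

\subsection{Systolic groups}
We answer Question~\ref{q:main} positively, for all subgroups at once and in the stronger form of uniform non-amenability.

\begin{thmintro}[uniform non-amenability]\label{thm:systolic}
Let $G$ be a systolic group. There is $c>0$ such that, for every finite $S\subset G$, either $\langle S\rangle$ is virtually abelian, or $\Fol(S)\ge c$ and $\omega(S)\ge1+c$.
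\end{thmintro}

In particular, finitely generated amenable subgroups of systolic groups are virtually abelian. The corresponding statement for soluble subgroups is the solvable subgroup theorem, see \cite{Prytula}.

\begin{corintro}\label{cor:examples}
The conclusion of Theorem~\ref{thm:systolic} holds for groups with a finite classical or graphical $C(6)$ presentation, for Artin groups of large type, and for groups acting properly and cocompactly on a (possibly exotic) building of type $\widetilde A_2$.
\end{corintro}

\subsection{A criterion in terms of medians}
We use only one property of systolic complexes. Call a connected graph \emph{$p$-unimodal} if, for every non-negative linear combination $f$ of finitely many distance functions $d(\cdot,z)$, each vertex $x$ that minimises $f$ on the ball of radius $p$ about $x$ is a global minimiser. This property was studied by Bandelt and Chepoi for $p=1$ \cite{BC}. The general case was studied by B\'en\'eteau, Chalopin, Chepoi and Vax\`es \cite{BCCV}, who proved it with $p=2$ for $1$-skeleta of systolic complexes and for several other classes (see Theorem~\ref{thm:classes}). Below, $\|\cdot\|$ is the $\ell^1$-norm.

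\begin{thmintro}[almost invariant measures]\label{thm:main}
For all $p,\Delta,\sigma\ge1$ there is $\epsilon>0$ with the following property. Let a group $G$ act on a connected graph $X$, and assume that:
\begin{enumerate}
\item $X$ is $p$-unimodal and has valence at most $\Delta$;
\item vertex stabilisers have order at most $\sigma$.
\end{enumerate}
Let $S\subset G$ be finite. If some finitely supported probability measure $\nu$ on the vertices of $X$ satisfies $\|s\nu-\nu\|\le\epsilon$ for all $s\in S$, then $\langle S\rangle$ is virtually abelian.
\end{thmintro}

The difficulty is that the elements of $S$ may move every vertex arbitrarily far. We take a vertex $x$ minimising the average distance to a $\nu$-random point $z$. If $g$ almost preserves $\nu$ then, however large $d(x,gx)$ is, the integer $d(gx,z)-d(x,z)$ turns out to be determined \emph{exactly}, for most $z$, by the variation of $d(\cdot,z)$ near $x$. In a limit this gives boundedly many characters on a subgroup of finite index. Their common kernel almost preserves a new measure, carried by intersections of spheres, and we repeat the argument. The key step is that this process stabilises after a bounded number of rounds (Proposition~\ref{prop:stabilisation}).

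The idea of averaging convex functions against an invariant measure to obtain characters is taken from Adams and Ballmann's work on amenable groups acting on $\mathrm{CAT}(0)$ spaces \cite{AB}. Linear programming is already used to study medians in \cite{BC,BCCV}, and we use ultraproducts to obtain uniform constants as in \cite{BGT}. Our argument gives no explicit value of $\epsilon$, and it does not produce free subgroups.

\subsection{Organisation of this paper}
Section~\ref{sec:prelim} contains three lemmas on medians. In Section~\ref{sec:stabilisation} we compare the medians of nearby measures and prove the stabilisation statement. Section~\ref{sec:ultra} constructs the characters. In Section~\ref{sec:proof} we use them to control abelian subgroups, and then to prove Theorem~\ref{thm:main}. Theorem~\ref{thm:systolic} and Corollary~\ref{cor:examples} are deduced in Section~\ref{sec:examples}, which ends with examples and questions.

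\section{Preliminaries on medians}\label{sec:prelim}

\begin{notation}
Fix $p,\Delta,\sigma$. An action $G\curvearrowright X$ satisfying (1) and (2) of Theorem~\ref{thm:main} is called \emph{admissible}. Until Section~\ref{sec:examples}, all graphs satisfy (1). We identify a graph with its vertex set, and write $B(x,R)$ for closed balls. Put
\[
b=(\Delta+1)^p,\qquad m=(2p+1)^b,
\]
so that $|B(x,p)|\le b$. A \emph{constant} is a number depending only on $p,\Delta,\sigma$. Inequalities between vectors are meant coordinatewise.
\end{notation}

\begin{defi}[weights, medians and types]
A \emph{weight} is a finitely supported function $w\colon X\to[0,\infty)$, also viewed as a measure of total mass $\|w\|$. A \emph{median} of $w$ is a minimiser of $f_w=\sum_zw(z)d(\cdot,z)$. The \emph{type of $z$ at $x$} is the vector
\[
\tau_x(z)=\bigl(d(u,z)-d(x,z)\bigr)_{u\in B(x,p)}\in\R^{B(x,p)}.
\]
We write $\tau_x(w)=\sum_zw(z)\tau_x(z)$.
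\end{defi}

Medians exist because $X$ is locally finite. The entries of a type are integers in $[-p,p]$, so there are at most $m$ types at each vertex. Unimodality says exactly that
\begin{equation}\label{eq:local}
x\text{ is a median of }w\iff\tau_x(w)\ge0.
\end{equation}
For vertices $x,y$ and a type $t$ at $x$, put
\[
c_{x,y}(t)=\min\{d(y,z)-d(x,z):\tau_x(z)=t\}.
\]

\begin{lem}[supporting vectors]\label{lem:support}
For all $x,y\in X$ there is a vector $\psi_{x,y}\ge0$ in $\R^{B(x,p)}$ such that, for all $z\in X$,
\[
\langle\psi_{x,y},\tau_x(z)\rangle\le c_{x,y}(\tau_x(z))\le d(y,z)-d(x,z).
\]
\end{lem}

\begin{proof}
The second inequality holds by definition. By Farkas' lemma, the finite system $\psi\ge0$, $\langle\psi,t\rangle\le c_{x,y}(t)$ has a solution provided that $\sum_ta_tc_{x,y}(t)\ge0$ whenever $a_t\ge0$ and $\sum_ta_tt\ge0$. Given such numbers $a_t$, let $w$ put mass $a_t$ on a vertex of type $t$ realising $c_{x,y}(t)$. By \eqref{eq:local}, $x$ is a median of $w$, so $\sum_ta_tc_{x,y}(t)=f_w(y)-f_w(x)\ge0$.
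\end{proof}

We fix a choice of the vectors $\psi_{x,y}$.

\begin{lem}[common medians]\label{lem:tight}
If $x$ and $y$ are both medians of $w$, then both inequalities of Lemma~\ref{lem:support} are equalities for every $z\in\supp w$.
\end{lem}

\begin{proof}
Summing them against $w$ gives $0\le\langle\psi_{x,y},\tau_x(w)\rangle\le f_w(y)-f_w(x)=0$.
\end{proof}

The next lemma turns approximate medians into exact ones. It relies on Hoffman's theorem \cite{Hoffman}: for each real matrix $M$ there is a number $\kappa$ such that, if the system $M\xi\le a$ has a solution and $\xi_0$ violates each of its inequalities by at most $\delta$, then some solution $\xi$ satisfies $\|\xi-\xi_0\|\le\kappa\delta$. The number $\kappa$ does not depend on $a$.

\begin{lem}[trimming]\label{lem:trim}
There is a constant $\kappa$ with the following property. Let $\Omega$ be a finite set, let $w\colon\Omega\to[0,\infty)$, and let $\theta\colon\Omega\to\{-p,\dots,p\}^k$ with $k\le2b$. If $\delta\ge0$ and every coordinate of $\sum_zw(z)\theta(z)$ is at least $-\delta$, then there is $w'$ with
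\[
0\le w'\le w,\qquad\|w-w'\|\le\kappa\delta,\qquad\sum_zw'(z)\theta(z)\ge0.
\]
\end{lem}

\begin{proof}
Padding with zeros, assume $k=2b$. For $t\in\{-p,\dots,p\}^{2b}$ put $W_t=w(\theta^{-1}(t))$. The system $0\le\xi_t\le W_t$, $\sum_t\xi_tt\ge0$ has the solution $0$, and its matrix depends only on $p$ and $b$. Hoffman's theorem gives a solution $\xi$ with $\|\xi-W\|\le\kappa\delta$. Multiply $w$ by $\xi_t/W_t$ on each set $\theta^{-1}(t)$ of positive mass.
\end{proof}

\section{Almost invariant weights and stabilisation}\label{sec:stabilisation}

\subsection{Medians of nearby weights}
The estimate below is independent of $d(x,y)$.

\begin{prop}\label{prop:lock}
Let $x$ be a median of $w$ and let $y$ be a median of $\widetilde w$. Then
\[
d(y,z)-d(x,z)=c_{x,y}(\tau_x(z))
\]
for all $z$ outside a set of $w$-mass at most $\kappa p\|w-\widetilde w\|$.
\end{prop}

\begin{proof}
We have $\tau_x(w)\ge0$ and $\tau_y(w)\ge-p\|w-\widetilde w\|$. Apply Lemma~\ref{lem:trim} with $\theta=(\tau_x,\tau_y)$. By \eqref{eq:local}, both $x$ and $y$ are medians of the resulting weight $w'$. By Lemma~\ref{lem:tight} the equality holds on $\supp w'$, whose complement has $w$-mass at most $\|w-w'\|$.
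\end{proof}

\subsection{Refining a weight}
The distances to typical points of a weight need not distinguish a median from other vertices. For example, in the equilateral triangulation of the plane, two spheres can meet in a long segment. We therefore add a little mass along intersections of spheres.

Put $C=m^2+\kappa p(m^2+2)$. Choose constants $\eta\in(0,1/2]$ and then $n\ge1$ such that
\begin{equation}\label{eq:constants}
(mC+1)\eta+\kappa p(mC+3)\eta\le\tfrac14,
\qquad
m^2\bigl(1-\tfrac12\eta^{b+1}\bigr)^n\le\eta.
\end{equation}

\begin{defi}[derived measure]
Let $w$ be a non-zero weight and let $x\in X$. Let $\mathbf z=(z_1,\dots,z_n)$ be a sample of independent points with law $w/\|w\|$, and put
\[
Y_x(\mathbf z)=\{y\in X:d(y,z_k)=d(x,z_k)\text{ for }1\le k\le n\}.
\]
This is a finite set containing $x$. We denote by $D(w,x)$ the law of a point chosen uniformly in the random set $Y_x(\mathbf z)$. It is a weight of mass $1$.
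\end{defi}

\begin{lem}\label{lem:derived}
If $\|w\|\ge1$ and $g$ is an automorphism of $X$, then
\[
\|gD(w,x)-D(w,x)\|\le n\|gw-w\|+2n\,w\bigl(\{z:d(gx,z)\ne d(x,z)\}\bigr).
\]
\end{lem}

\begin{proof}
We have $gD(w,x)=D(gw,gx)$. Comparing the laws of the samples shows that the first term bounds $\|D(gw,gx)-D(w,gx)\|$. The second bounds $\|D(w,gx)-D(w,x)\|$, since $Y_{gx}(\mathbf z)=Y_x(\mathbf z)$ whenever each $z_k$ is equidistant from $x$ and $gx$.
\end{proof}

\begin{defi}[refinement]
A \emph{refinement} of a weight $\nu$ of mass $1$ is a sequence $(w_j,x_j)_{0\le j\le b+1}$ in which $w_0=\nu$, each $x_j$ is a median of $w_j$, and
\[
w_{j+1}=w_j+\eta^{j+1}D(w_j,x_j).
\]
\end{defi}

Note that $1\le\|w_j\|\le2$ and $\|w_{b+1}-w_j\|\le2\eta^{j+1}$.

\begin{prop}[stabilisation]\label{prop:stabilisation}
For every refinement there is $j\le b$ such that, for all $y\ne x_j$,
\[
w_j\bigl(\{z:d(y,z)\ne d(x_j,z)\}\bigr)\ge\frac1{2n}.
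\]
\end{prop}

\begin{proof}
We view all stages from the last median $x_*=x_{b+1}$, and abbreviate $\tau=\tau_{x_*}$ and $\psi_y=\psi_{x_*,y}$. Let $V_j\subset\R^{B(x_*,p)}$ be the span of the types $t$ with $w_j(\tau^{-1}(t))>C\eta^{j+1}$. Then $V_0\subset\dots\subset V_{b+1}$, and these spaces have dimension at most $b$. Hence $V_j=V_{j+1}$ for some $j\le b$. Fix such a $j$, and write $x=x_j$ and $\mu=D(w_j,x)$. We will show that $\mu(x_*)\ge3/4$.

\smallskip
\noindent\textbf{Step 1: a weight with medians $x$ and $x_*$.}
The fibres of $(\tau_x,\tau)$ partition $X$ into at most $m^2$ \emph{classes}. Call a class \emph{heavy} if its $w_j$-mass is at least $\eta^{j+1}$, and let $\overline w$ be the restriction of $w_j$ to the heavy classes. Then $\|w_j-\overline w\|\le m^2\eta^{j+1}$. Since $\tau_x(w_j)\ge0$ and $\tau(w_{b+1})\ge0$, all coordinates of $\tau_x(\overline w)$ and $\tau(\overline w)$ are at least $-p(m^2+2)\eta^{j+1}$. Lemma~\ref{lem:trim} gives a weight $u\le\overline w$ with
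\[
\tau_x(u)\ge0,\qquad\tau(u)\ge0,\qquad\|w_j-u\|\le C\eta^{j+1}.
\]
By the last inequality, $V_j$ is contained in the span of $\tau(\supp u)$.

\smallskip
\noindent\textbf{Step 2: comparing supporting vectors.}
Call a sample $\mathbf z$ \emph{complete} if it meets every heavy class. By \eqref{eq:constants}, this happens with probability at least $1-\eta$.

Let $\mathbf z$ be complete and let $y\in Y_x(\mathbf z)$. Move the $u$-mass of each heavy class to a sample point in that class, and call the resulting weight $u'$. This changes neither $\tau_x(u)$ nor $\tau(u)$, so $x$ and $x_*$ are medians of $u'$. As $f_{u'}(y)=f_{u'}(x)$, so is $y$. For $z\in\supp u'$, two applications of Lemma~\ref{lem:tight} give
\[
\langle\psi_y,\tau(z)\rangle=d(y,z)-d(x_*,z)=d(x,z)-d(x_*,z)=\langle\psi_x,\tau(z)\rangle.
\]
Since $\tau(\supp u')=\tau(\supp u)$, the vectors $\psi_y$ and $\psi_x$ define the same functional on $V_j$.

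Let $E$ be the set of $y\in\supp\mu$ such that $\tau(y)\in V_j$ and $y\in Y_x(\mathbf z)$ for some complete $\mathbf z$. Lemma~\ref{lem:support}, applied with $z=y$, now gives
\begin{equation}\label{eq:negative}
\langle\psi_x,\tau(y)\rangle=\langle\psi_y,\tau(y)\rangle\le-d(x_*,y)\qquad\text{for all }y\in E.
\end{equation}
A type outside $V_j=V_{j+1}$ has $w_{j+1}$-mass at most $C\eta^{j+2}$, and hence $\mu$-mass at most $C\eta$. Therefore
\begin{equation}\label{eq:E}
\mu(X\setminus E)\le(mC+1)\eta.
\end{equation}

\smallskip
\noindent\textbf{Step 3: concentration of $\mu$.}
Let $\Omega$ be the disjoint union of $\supp w_j$ and $E$. On the first part use the weight $w_j$ and the vectors $\theta=(\tau_x,\tau)$. On the second use the weight $\eta^{j+1}\mu|_E$ and the vectors $\theta=(0,\tau)$. We have $\tau_x(w_j)\ge0$, and by \eqref{eq:E} the weight $w_j+\eta^{j+1}\mu|_E$ is within $(mC+3)\eta^{j+2}$ of $w_{b+1}$. So Lemma~\ref{lem:trim} applies with $\delta=p(mC+3)\eta^{j+2}$. It gives weights $v\le w_j$ and $v'\le\eta^{j+1}\mu|_E$ such that
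\[
\tau_x(v)\ge0,\qquad\tau(v+v')\ge0,\qquad\|v'\|\ge\tfrac34\eta^{j+1},
\]
where the last bound uses \eqref{eq:constants} and \eqref{eq:E}. By Lemma~\ref{lem:support} and \eqref{eq:negative},
\[
0\le\langle\psi_x,\tau(v+v')\rangle\le f_v(x)-f_v(x_*)-\sum_yv'(y)\,d(x_*,y).
\]
Since $x$ is a median of $v$, we have $f_v(x)\le f_v(x_*)$. Thus $v'$ is supported on $\{x_*\}$, and $\mu(x_*)\ge3/4$.

\smallskip
To conclude, note that the uniform measure on a set with at least two elements has no atom of mass greater than $1/2$. So, with probability at least $1/2$, the set $Y_x(\mathbf z)$ is a singleton, necessarily $\{x\}$. Let $y\ne x$, and let $q$ be the mass of $\{z:d(y,z)\ne d(x,z)\}$ for $w_j/\|w_j\|$. The probability that $y\in Y_x(\mathbf z)$ is $(1-q)^n$. Hence $1-nq\le(1-q)^n\le1/2$, and the statement follows as $\|w_j\|\ge1$.
\end{proof}

\section{Almost stabilisers in ultraproducts}\label{sec:ultra}

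Fix a non-principal ultrafilter $\U$ on the positive integers. Limits are taken along $\U$, and ``for most $i$'' means for a set of indices belonging to $\U$. Given admissible actions $G_i\curvearrowright X_i$, let $\bG$ be the ultraproduct of the $G_i$, whose elements we write as $g=(g_i)$. Let $\bZ$ be the ultrapower of $\Z$, which is a torsion-free abelian group.

For subsets $A_i\subset G_i$, let $[A_i]=\{g\in\bG:g_i\in A_i\text{ for most }i\}$. We often use the following \emph{transfer} principle: if each $g\in[A_i]$ is such that $g_i$ has a given property for most $i$, then, for most $i$, all elements of $A_i$ have that property. Indeed, otherwise a sequence of counterexamples defines an element of $[A_i]$. Similarly, $[A_i]$ has at most $k$ elements if and only if $|A_i|\le k$ for most $i$. Every finite subgroup of $\bG$ has the form $[C_i]$, where $C_i\le G_i$ is isomorphic to it for most $i$.

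\begin{defi}[almost stabiliser]
Let $\nu_i$ be a weight of mass $1$ on $X_i$. The \emph{almost stabiliser} of $(\nu_i)$ is the subgroup
\[
\Gamma=\{g\in\bG:\lim\|g_i\nu_i-\nu_i\|=0\}.
\]
\end{defi}

\begin{prop}[characters]\label{prop:series}
Suppose that $\nu_i$ is supported in a ball $B(o_i,R_i)$. There are subgroups
\[
\Gamma=\Gamma_0\ge\Lambda_0\ge\Gamma_1\ge\Lambda_1\ge\dots\ge\Lambda_b\ge\Gamma_{b+1}
\]
and, for each $j\le b$, a set $P_j$ of at most $m$ maps $\beta\colon\bG\to\bZ$, each induced by a sequence of maps $\beta_i\colon G_i\to\Z$, such that:
\begin{enumerate}
\item $\Lambda_j$ is the kernel of a homomorphism $\Gamma_j\to\operatorname{Sym}(m)$;
\item each $\beta\in P_j$ restricts to a homomorphism on $\Lambda_j$, and $\Gamma_{j+1}$ is the common kernel of these homomorphisms;
\item if $g\in\Gamma_j$ and $\beta\in P_j$, then $|\beta_i(g_i)|\le6\cdot4^bR_i$ for most $i$;
\item $|\Gamma_{b+1}|\le\sigma$.
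\end{enumerate}
\end{prop}

\begin{proof}
Choose a refinement $(w_{j,i},x_{j,i})_j$ of each $\nu_i$. We construct the subgroups inductively so that $\lim\|g_iw_{j,i}-w_{j,i}\|=0$ for all $g\in\Gamma_j$. Suppose that $\Gamma_j$ has been defined, and write $w_i=w_{j,i}$ and $x_i=x_{j,i}$. A sequence of subsets of the $X_i$ is \emph{negligible} if its $w_i$-masses tend to $0$. Translation by an element of $\Gamma_j$ does not change the limit of the masses of a sequence of subsets.

Partition $X_i$ according to the type at $x_i$ into sets $Q_i^1,\dots,Q_i^m$, some of which may be empty. Call $k$ \emph{essential} if $\lim w_i(Q_i^k)>0$. For essential $k$, and for those $i$ with $Q_i^k\neq\varnothing$, put
\[
\beta_i^k(h)=\min\{d(hx_i,z)-d(x_i,z):z\in Q_i^k\}\qquad(h\in G_i).
\]
Let $P_j$ be the set of the induced maps $\beta^k$. For $g\in\Gamma_j$, the vertex $g_ix_i$ is a median of $g_iw_i$. So Proposition~\ref{prop:lock} shows that
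\begin{equation}\label{eq:beta}
d(g_ix_i,z)-d(x_i,z)=\beta_i^k(g_i)\qquad\text{for all }z\in Q_i^k\text{ outside a negligible sequence of sets.}
\end{equation}

The group $\Gamma_j$ acts on the functions $\Gamma_j\to\bZ$ vanishing at $1$ by
\[
(g\cdot\beta)(h)=\beta(g^{-1}h)-\beta(g^{-1}).
\]
We claim that it permutes the restrictions to $\Gamma_j$ of the elements of $P_j$. Let $g\in\Gamma_j$ and let $k$ be essential. There is $l$ such that the sets $U_i=Q_i^k\cap g_i^{-1}Q_i^l$ have positive limit mass, and $l$ is then essential. Given $h\in\Gamma_j$, for most $i$ we can choose $z_i\in U_i$ such that \eqref{eq:beta} holds for $h$ at $z_i$, and for both $g$ and $gh$ at $g_iz_i$. Then
\[
\beta_i^l(g_ih_i)-\beta_i^l(g_i)=d(g_ih_ix_i,g_iz_i)-d(g_ix_i,g_iz_i)=\beta_i^k(h_i).
\]
Thus $g^{-1}\cdot\beta^l=\beta^k$, that is, $g\cdot\beta^k=\beta^l$, as claimed.

Let $\Lambda_j$ be the kernel of this permutation action. For $g,h\in\Lambda_j$ and $\beta\in P_j$, the identity $g^{-1}\cdot\beta=\beta$ gives $\beta(gh)=\beta(g)+\beta(h)$. Define $\Gamma_{j+1}$ as in (2). By \eqref{eq:beta},
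\begin{equation}\label{eq:kernel}
\lim w_i\bigl(\{z:d(g_ix_i,z)\ne d(x_i,z)\}\bigr)=0\qquad\text{for all }g\in\Gamma_{j+1}.
\end{equation}
Lemma~\ref{lem:derived} now gives $\lim\|g_iw_{j+1,i}-w_{j+1,i}\|=0$ for these $g$. This completes the induction and proves (1) and (2).

For (3), let $w\neq0$ be supported in $B(o,R)$ and have median $x$. Since $f_w(x)\le f_w(o)$, some point of $\supp w$ is within $R$ of $x$. So $\supp w\subset B(x,3R)$, and $D(w,x)$ is supported in $B(o,4R)$. By induction,
\[
\supp w_{j,i}\subset B(o_i,4^jR_i)\cap B(x_{j,i},3\cdot4^jR_i).
\]
If $g\in\Gamma_j$, then the supports of $w_{j,i}$ and $g_iw_{j,i}$ meet for most $i$. Hence $|\beta_i(g_i)|\le d(x_{j,i},g_ix_{j,i})\le6\cdot4^jR_i$.

For (4), a single index $j\le b$ satisfies Proposition~\ref{prop:stabilisation} for most $i$. By \eqref{eq:kernel}, every $g\in\Gamma_{j+1}$ has $g_ix_{j,i}=x_{j,i}$ for most $i$. So $|\Gamma_{b+1}|\le|\Gamma_{j+1}|\le\sigma$.
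\end{proof}

\section{Abelian subgroups and the proof of the criterion}\label{sec:proof}

Proposition~\ref{prop:series} shows that almost stabilisers are virtually soluble. This does not yet pass to the groups $G_i$, because finitely generated soluble groups need not be finitely presented. We close the gap with translation lengths, in the manner of Gersten--Short \cite{GS} and Conner \cite{Conner}. The relevance of the action of commensurators on abelian subgroups was brought out by Leary and Minasyan \cite{LM}.

\subsection{Translation lengths and commensurators}
For an automorphism $g$ of $X$, let $\ell(g)=\lim_{k\to\infty}d(o,g^ko)/k$. This does not depend on $o$, is invariant under conjugation, and satisfies $\ell(g^k)=|k|\ell(g)\le d(o,g^ko)$. It is subadditive on commuting elements.

If $A\le G$ is free abelian of finite rank, its \emph{commensurator} $\Comm_G(A)$ consists of the $g\in G$ such that $A\cap gAg^{-1}$ has finite index in both $A$ and $gAg^{-1}$. Conjugation induces a homomorphism $\rho_A\colon\Comm_G(A)\to\operatorname{GL}(A\otimes\Q)$.

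\begin{prop}\label{prop:abelian}
There is a constant $r$ such that, for every admissible action $G\curvearrowright X$:
\begin{enumerate}
\item elements $g$ with $\ell(g)=0$, and finite subgroups of $G$, have order at most $r$;
\item $m!\,\ell(g)\in\Z$ for all $g\in G$;
\item free abelian subgroups of $G$ have rank at most $r$;
\item for every free abelian $A\le G$, the image of $\rho_A$ has order at most $r$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $e=m!$. In the notation of Proposition~\ref{prop:series}, we have $g^e\in\Lambda_j$ whenever $g\in\Gamma_j$.

\smallskip
(1) Suppose that there are admissible actions $G_i\curvearrowright X_i$ and elements $g_i\in G_i$ of order at least $i$, possibly infinite, with $\ell(g_i)=0$. Pick $o_i\in X_i$. As $\ell(g_i)=0$, there is $k_i\ge1$ such that $d(o_i,g_i^lo_i)\le R_i:=k_i/i$ for $0\le l<ik_i$. Let $\nu_i$ be the average of the Dirac masses at these $ik_i$ points. The group
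\[
H=\{(g_i^{l_i}):\textstyle\sup_i|l_i|/k_i<\infty\}
\]
lies in the almost stabiliser of $(\nu_i)$.

We show by induction that the subgroup $H^{e^j}$ of $e^j$-th powers lies in $\Gamma_j$. If this holds for $j$, then $H^{e^{j+1}}\le\Lambda_j$. Put $h_i=g_i^{e^{j+1}}$, and let $\beta\in P_j$ and $L\ge1$. By transfer, for most $i$ we have $\beta_i(h_i^{l+1})=\beta_i(h_i^l)+\beta_i(h_i)$ for all $|l|\le Lk_i$. Hence $\beta_i(h_i^l)=l\beta_i(h_i)$ in this range. Taking $l=k_i$ and using Proposition~\ref{prop:series}(3), we get $|\beta_i(h_i)|\le6\cdot4^b/i$. So the integer $\beta_i(h_i)$ vanishes for most $i$. Thus $\beta$ vanishes on $H^{e^{j+1}}$, which completes the induction. As $\Gamma_{b+1}$ is finite, $(g_i)$ has finite order in $\bG$, a contradiction.

Next, suppose that there are finite subgroups $F_i\le G_i$ with $|F_i|\ge i$. Let $\nu_i$ be uniform on an orbit of $F_i$. Then $[F_i]\le\Gamma$, and $[F_i]$ is a torsion group by what we have just proved. Since $\bZ$ is torsion-free, $[F_i]\cap\Lambda_j\le\Gamma_{j+1}$ for all $j$. So $[F_i]$ has order at most $e^{b+1}\sigma$, a contradiction.

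\smallskip
(2) Use the constant sequence of actions, and let $\nu_i$ be the average of the Dirac masses at the points $g^lo$, $|l|\le i$. Let $x_i=x_{0,i}$ be the median of $\nu_i$ used in Proposition~\ref{prop:series}. Then $g\in\Gamma_0$, and $h=g^e\in\Lambda_0$. Let $\beta\in P_0$ and $k\ge1$. By \eqref{eq:beta}, for most $i$ there is $z\in\supp\nu_i$ with
\[
k|\beta_i(h)|=|\beta_i(h^k)|=|d(x_i,h^{-k}z)-d(x_i,z)|\le d(o,h^ko).
\]
Put $a=\ell(g)$ and $a'=\lfloor ea\rfloor/e$. Taking $k$ large, we see that the integers $\beta_i(h)$ satisfy $|\beta_i(h)|\le ea'$ for most $i$.

Let $u_i(l)=d(x_i,g^lo)$. In the rest of this step, $o(\cdot)$ refers to limits along $\U$. By \eqref{eq:beta}, we have $|u_i(l-e)-u_i(l)|\le ea'$ for all but $o(i)$ of the integers $l\in[-i,i]$. Since $u_i$ is $d(o,go)$-Lipschitz, it follows that
\[
|u_i(l)-u_i(l')|\le a'|l-l'|+o(i)
\]
uniformly on $[-i,i]$. Also $u_i(i)+u_i(-i)\ge2ai$ by the triangle inequality. Therefore
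\[
\sum_{|l|\le i}u_i(l)\ge\sum_{l=1}^i\bigl(2ai-2a'(i-l)\bigr)-o(i^2)=(2a-a')i^2-o(i^2).
\]
As $x_i$ is a median, the left-hand side is at most $\sum_{|l|\le i}d(o,g^lo)=ai^2+o(i^2)$. Hence $a\le a'$, so $ea$ is an integer.

\smallskip
(3) Let $\Z^k\le G$, written additively. Let $\nu_i$ be the image under an orbit map of the uniform measure on $\{-i^2,\dots,i^2\}^k$. We can take $R_i=O(i^2)$. The sets $A_i^0=\{-i,\dots,i\}^k$ satisfy $[A_i^0]\subset\Gamma_0$.

Suppose that finite sets $A_i^j\subset\Z^k$ satisfy $[A_i^j]\subset\Gamma_j$. Then $[eA_i^j]\subset\Lambda_j$. By Proposition~\ref{prop:series}(3) and transfer, the map $(\beta_i)_{\beta\in P_j}$ takes $O(i^{2m})$ values on $eA_i^j$ for most $i$. Take a largest fibre, and translate it so that it contains $0$. The resulting sets $A_i^{j+1}$ satisfy $[A_i^{j+1}]\subset\Gamma_{j+1}$ and $|A_i^j|\le O(i^{2m})|A_i^{j+1}|$. Since $|A_i^{b+1}|\le\sigma$ for most $i$, we obtain $k\le2m(b+1)$.

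\smallskip
(4) We may assume that $A$ is non-trivial. The function $e\ell$ extends to a seminorm on $A\otimes\R$. By (1) and (2), it takes positive integer values on $A\setminus\{0\}$. It is a norm, for otherwise its open unit ball would have infinite volume and would contain a non-zero lattice point, by Minkowski's convex body theorem. By a theorem of Thurston \cite[Theorem~2]{Thurston}, a norm on $\R^k$ with integer values on $\Z^k$ has a polytope as its unit ball. The image of $\rho_A$ preserves this polytope, so it is finite. Finally, the order of a finite subgroup of $\operatorname{GL}_k(\Q)$ is bounded in terms of $k$, which is bounded by (3). It remains to take $r$ larger than all of the bounds obtained.
\end{proof}

\subsection{Soluble subgroups of the ultraproduct}
Let $\bG$ be as in Section~\ref{sec:ultra}. By Proposition~\ref{prop:abelian}(1), its finite subgroups have order at most $r$, so \emph{its locally finite subgroups are finite}.

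A group is \emph{finite-by-abelian} if its commutator subgroup is finite. If $A\le\bG$ is finite-by-abelian, then its torsion elements form a locally finite, hence finite, characteristic subgroup $T$, and $A/T$ is torsion-free abelian.

\begin{lem}\label{lem:FC}
If $N\le\bG$ is virtually finite-by-abelian, then it has a characteristic finite-by-abelian subgroup of finite index.
\end{lem}

\begin{proof}
Let $A$ consist of the elements of $N$ with finite conjugacy class. It is a characteristic subgroup, and it contains every finite-by-abelian subgroup of finite index. A group whose conjugacy classes are all finite has locally finite commutator subgroup \cite{Neumann}. So $[A,A]$ is finite.
\end{proof}

\begin{lem}[normalising implies commensurating]\label{lem:comm}
Let $A\le\bG$ be finite-by-abelian, with torsion subgroup $T$. There are free abelian subgroups $A_i\le G_i$ such that, for every $g\in\bG$ normalising $A$:
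\begin{enumerate}
\item $g_i\in\Comm_{G_i}(A_i)$ for most $i$;
\item if $\rho_{A_i}(g_i)=1$ for most $i$, then $g$ acts trivially on $A/T$.
\end{enumerate}
In particular, the normaliser of $A$ acts on $A/T$ through a finite group.
\end{lem}

\begin{proof}
Let $q=|[A,A]|$. For $a,a'\in A$, the element $a^{q!}$ centralises $[A,A]$, so $[a^{q!q},a']=[a^{q!},a']^q=1$. Thus every element of $A$ has a central power. Let $B$ be the group of $|T|$-th powers of central elements of $A$. It is characteristic in $A$, it is torsion-free abelian, and it contains a positive power of each element of $A$.

For a finite set $F\subset B$, the $i$-th coordinates of its elements generate an abelian group for most $i$. The torsion-free rank of this group is at most $r$, so it takes a single value for most $i$. Choose $F$ maximising this value, and let $A_i$ be a free abelian subgroup of finite index in the corresponding group. (For the remaining indices take $A_i$ trivial.) By maximality, for every finite $F'$ with $F\subset F'\subset B$, the coordinates of $F'$ generate a group containing $A_i$ with finite index, for most $i$. Taking $F'=F\cup gFg^{-1}$ proves (1).

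For (2), let $a\in B$. For most $i$, some positive power of $a_i$ lies in $A_i$, and so some positive power of $a_i$ commutes with $g_i$. Since $a$ and $gag^{-1}$ commute, the coordinates of $a^{-1}gag^{-1}\in B$ then have finite order, which is at most $r$. As $B$ is torsion-free, $g$ centralises $B$. Roots are unique in $A/T$, so $g$ acts trivially on it.

The last assertion holds because $g\mapsto(\rho_{A_i}(g_i))$ is a homomorphism from the normaliser to an ultraproduct of groups of order at most $r$.
\end{proof}

\begin{lem}\label{lem:extension}
Let $N\trianglelefteq M\le\bG$ with $M/N$ abelian. If $N$ is virtually finite-by-abelian, then so is $M$.
\end{lem}

\begin{proof}
Let $A\le N$ be given by Lemma~\ref{lem:FC}, and let $T$ be its torsion subgroup. By Lemma~\ref{lem:comm}, the subgroup $M_1\le M$ acting trivially on each of $T$, $A/T$ and $N/A$ has finite index. Its intersections with the terms of the series $1\le T\le A\le N\le M$ form a central series, so $M_1$ is nilpotent. Its torsion subgroup is locally finite, hence finite, and we write it as $[C_i]$.

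It suffices to show that $M_1/[C_i]$ is abelian. If not, there are $g,h\in M_1$ such that $z=[g,h]$ has infinite order and is central modulo $[C_i]$. For most $i$, the elements $g_i,h_i$ normalise the finite group $C_i$ and commute with $z_i$ modulo $C_i$. For such $i$ we have $z_i^{k^2}\in[g_i^k,h_i^k]C_i$ for all $k$, so $\ell(z_i)=0$. By Proposition~\ref{prop:abelian}(1), $z$ has finite order, a contradiction.
\end{proof}

Applying Lemma~\ref{lem:extension} along the series of Proposition~\ref{prop:series}, starting from the finite group $\Gamma_{b+1}$, we obtain:

\begin{cor}\label{cor:almost}
Every almost stabiliser is virtually finite-by-abelian.
\end{cor}

\subsection{Proof of Theorem~\ref{thm:main}}
Suppose that no $\epsilon$ works. Then there are admissible actions $G_i\curvearrowright X_i$, weights $\nu_i$ of mass $1$ and finite sets $S_i\subset G_i$ such that $\|s\nu_i-\nu_i\|\le1/i$ for all $s\in S_i$, while $H_i=\langle S_i\rangle$ is not virtually abelian. We may assume that $S_i$ is symmetric and contains $1$. We do not assume that $|S_i|$ is bounded.

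The almost stabiliser $\Gamma$ of $(\nu_i)$ contains $[S_i^k]$ for every $k$. By Corollary~\ref{cor:almost} and Lemma~\ref{lem:FC}, it has a normal finite-by-abelian subgroup $A$ of finite index. Let $T$ and $A_i$ be as in Lemma~\ref{lem:comm}. By transfer, for most $i$ the set $S_i$, and hence the whole group $H_i$, commensurates $A_i$. The kernel $K_i$ of $\rho_{A_i}$ in $H_i$ has index at most $r$, so by Schreier's lemma it is generated by $\Sigma_i=K_i\cap S_i^{2r}$.

Let $K\le\Gamma$ be generated by $[\Sigma_i]$. By Lemma~\ref{lem:comm}(2), it acts trivially on $A/T$. So the image of $K\cap A$ in $KT/T$ is central and has finite index. By Schur's theorem, $KT/T$ has finite commutator subgroup. Hence $[K,K]$ is finite, say $[K,K]=[C_i]$ with $C_i\le G_i$ finite.

By transfer, for most $i$ every element of $\Sigma_i$ normalises $C_i$, and every commutator of two elements of $\Sigma_i$ lies in $C_i$. Thus $[K_i,K_i]\le C_i$ is finite. Each of the finitely many generators of $K_i$ then has a centraliser of finite index, so the centre of $K_i$ has finite index. Therefore $H_i$ is virtually abelian for most $i$, a contradiction. \qed

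\section{Applications, examples and questions}\label{sec:examples}

\subsection{F\o lner constants and spectral gap}

\begin{cor}\label{cor:folner}
Let $G\curvearrowright X$ be admissible, let $\epsilon$ be as in Theorem~\ref{thm:main}, and let $S\subset G$ be a finite set such that $\langle S\rangle$ is not virtually abelian. Then $\Fol(S)\ge\epsilon/2$ and $\omega(S)\ge1+\epsilon/2$. Moreover, $\max_{s\in S}\|s\xi-\xi\|_2\ge\epsilon/2$ for every unit vector $\xi\in\ell^2(G)$.
\end{cor}

\begin{proof}
Pushing measures forward by an orbit map $G\to X$ is equivariant and does not increase $\ell^1$-norms. So, for each finitely supported probability measure $\lambda$ on $G$, there is $s\in S$ with $\|s\lambda-\lambda\|>\epsilon$. If $\lambda$ is uniform on $F$, then $\|s\lambda-\lambda\|=2|sF\setminus F|/|F|$. If $\lambda=|\xi|^2$, then $\|s\lambda-\lambda\|\le2\|s\xi-\xi\|_2$ by the Cauchy--Schwarz inequality. The last claim follows since finitely supported vectors are dense.
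\end{proof}

\subsection{Systolic groups and other examples}
The $p$-unimodal graphs are called graphs with \emph{$G^p$-connected medians} in \cite{BCCV}, after an equivalent condition established there. The following results hold for infinite graphs as well as finite ones (see \cite[Section~2.1]{BCCV}).

\begin{thm}[{\cite{BCCV,BC}}]\label{thm:classes}
Bridged graphs, weakly bridged graphs, graphs with convex balls, bucolic graphs and bipartite absolute retracts are $2$-unimodal. Median graphs and Helly graphs are $1$-unimodal.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:systolic}]
Let $G$ act properly and cocompactly on a systolic complex with $1$-skeleton $X$. Then $X$ is bridged \cite{Chepoi}, hence $2$-unimodal. The valences and the orders of the vertex stabilisers are bounded, so Corollary~\ref{cor:folner} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
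These groups are all systolic. For $C(6)$ groups this is due to Wise in the classical case, and to Osajda and Prytu\l a in the graphical case, which contains it \cite{OP}. For Artin groups of large type it is due to Huang and Osajda \cite{HO}. A building of type $\widetilde A_2$ is a simply connected triangle complex whose vertex links have girth $6$, so it is systolic.
\end{proof}

\begin{example}[products]
Corollary~\ref{cor:folner} applies in the same way to every class in Theorem~\ref{thm:classes}, and cocompactness is not needed. Moreover, a Cartesian product of finitely many $p$-unimodal graphs is $p$-unimodal, because $f_w$ is the sum of the corresponding functions for the marginals of $w$. So the conclusion of Theorem~\ref{thm:systolic} holds, for instance, for uniform lattices in products of locally finite systolic complexes, whether or not they are reducible.
\end{example}

\begin{example}[the bounds are needed]
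The lamplighter group $(\Z/2)\wr\Z$ is amenable and acts properly on a product of two trivalent trees. So the bound on stabilisers cannot be weakened to finiteness. Also, $\epsilon$ cannot depend on $p$ alone. Indeed, Grigorchuk and de la Harpe constructed groups commensurable to products of non-abelian free groups whose growth rates tend to $1$ \cite{GH}, and each of these acts with bounded stabilisers on a finite product of trees of bounded valence.
\end{example}

\subsection{Questions}
A uniform Tits alternative would give another explanation of Corollary~\ref{cor:folner}.

\begin{question}
Is there $N=N(p,\Delta,\sigma)$ such that, in the setting of Corollary~\ref{cor:folner}, two words of length at most $N$ in $S\cup S^{-1}$ generate a non-abelian free group?
\end{question}

Sums of distance functions on a $\mathrm{CAT}(0)$ space are convex, so their local minima are global. However, there are infinitely many types at a point, and Proposition~\ref{prop:lock} has no evident analogue.

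\begin{question}
Does every $\mathrm{CAT}(0)$ group that is not virtually abelian have uniform exponential growth?
\end{question}

\end{document}
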